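\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\newcommand{\claim}[2]{\medskip\noindent\textbf{Claim~#1.} \emph{#2}\smallskip}

\begin{document}

\title[Generators needed for diameter $d$]{The number of generators needed for diameter $d$ in Cayley graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A random subset of a group $G$ of order $n$ gives a Cayley graph of diameter $d$ only when its size reaches the order of $(n\log n)^{1/d}$. A problem of Rohrbach from 1937 asks whether every group has a subset $S$ of size $O(n^{1/d})$ with $S^d=G$.

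We show that the answer is yes for every $d$, and we find the best constant asymptotically: if $\eps>0$ and $d$ is large enough, then $(1+\eps)(d!\,n)^{1/d}$ elements suffice in every sufficiently large group. Abelian groups show that this is best possible.

The construction also determines, up to a factor $e^{o(d)}$, the answer to the postage stamp problem with $d$ stamps and many denominations.
\end{abstract}
\maketitle

\section{Introduction}

For a subset $S$ of a finite group $G$, the Cayley graph $\Gamma(G;S)$ is the graph on $G$ in which $g$ is joined to $sg$ for every $s\in S$. Write $S^d$ for the set of products of $d$ elements of $S$. If $S^d=G$, then $S$ is called a basis of order $d$. In this case $\Gamma(G;S)$ has diameter at most $d$, even when its edges are directed. We denote by $b_d(G)$ the least size of such a basis.

If $G$ is abelian of order $n$, then there are at most $\binom{|S|+d}{d}$ products of at most $d$ elements of $S$, and so
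\begin{equation}\label{EQ:lower}
b_d(G)\geq (d!\,n)^{1/d}-d.
\end{equation}
In $\Z_2^m$ every element is its own inverse, so there the same bound holds for every $S$ such that the undirected graph $\Gamma(G;S)$ has diameter at most $d$.

The obvious way to look for a small $S$ in an arbitrary group is to choose it at random. Christofides and Markstr\"om~\cite{CM} found the extreme thresholds for diameter 2 in this model, and Christofides, Markstr\"om and Savvidou~\cite{CMS} treated larger diameters. For fixed $d$, a random set of expected size $(1+\eps)(d!\,n\log n)^{1/d}$ gives diameter at most $d$ with high probability in every group, while one of expected size $(\frac12-\eps)(n\log n)^{1/d}$ fails with high probability in every group. So random sets achieve the factor $d!$ of~\eqref{EQ:lower}, but they always lose a logarithm.

Whether the logarithm can be avoided is an old problem. Rohrbach~\cite{R1,R2} asked whether for every $d$ there is a constant $c$ such that $b_d(G)\leq cn^{1/d}$ for all groups of order $n$. Nathanson~\cite{Nath} proved a bound of order $(n\log n)^{1/d}$. For $d=2$ the question was answered by Finkelstein, Kleitman and Leighton~\cite{FKL} and by Kozma and Lev~\cite{KL1}, using the classification of finite simple groups. For general $d$, Jia~\cite{Jia} dealt with nilpotent groups, and Kozma and Lev~\cite{KL2} proved that $b_d(G)\leq(2d-1)n^{1/d}$ when all composition factors of $G$ are cyclic or alternating. Related exact factorisations are known for some families of classical groups~\cite{SSM}. As far as we know, the question has remained open for every $d\geq3$. Our first result answers it.

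\begin{theorem}\label{T:all}
There is an absolute constant $C$ with the following property. Let $G$ be a group of order $n$ and let $x_1,\ldots,x_d\geq1$ be real numbers with product at least $n$. Then $G=X_1\cdots X_d$ for some sets with $|X_i|\leq Cx_i$. In particular, $b_d(G)\leq Cdn^{1/d}$.
\end{theorem}

Since $(d!)^{1/d}\sim d/e$, the dependence on $d$ has the right order. However, the union of the factors in a decomposition $G=X_1\cdots X_d$ cannot be expected to have fewer than $dn^{1/d}$ elements, which is $e$ times the lower bound. Our main result closes this gap in every group.

\begin{theorem}\label{T:main}
For every $\eps>0$ there is a $d_0$ such that, if $d\geq d_0$ and $n$ is sufficiently large in terms of $d$ and $\eps$, then every group $G$ of order $n$ satisfies
\[
b_d(G)\leq(1+\eps)(d!\,n)^{1/d}.
\]
\end{theorem}

This is best possible by~\eqref{EQ:lower}. In other words, the optimal constant in Rohrbach's problem for large groups satisfies
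\[
\limsup_{|G|\to\infty}\frac{b_d(G)}{|G|^{1/d}}=(1+o(1))\frac de\qquad\text{as } d\to\infty.
\]
We do not determine this constant for any fixed $d\geq2$.

To our knowledge Theorem~\ref{T:main} is new even for cyclic groups; see~\cite{BEL} for earlier constructions of circulant graphs and digraphs of given diameter. For abelian groups the proof is elementary and gives an explicit error term.

\begin{theorem}\label{T:abelian}
Let $d\geq2$ and let $G$ be an abelian group whose order $n$ is sufficiently large in terms of $d$. Then
\[
b_d(G)=\left(1+O\left(\frac{\log d}{\sqrt d}\right)\right)(d!\,n)^{1/d}.
\]
\end{theorem}

Rohrbach came to his question from the postage stamp problem~\cite{R1}. This asks for the largest $N=n(d,k)$ for which there are $k$ positive integers such that each of $1,\ldots,N$ is a sum of at most $d$ of them, with repetitions allowed. For fixed $d$ and large $k$, the classical bounds are about $(k/d)^d$ from below and $k^d/d!$ from above, and their ratio is about $e^d$. Mrose~\cite{Mrose} improved the lower bound by a factor of about $2^{d/4}$, and all later constructions that we know of still leave an exponential gap. It turns out that the upper bound has the correct rate.

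\begin{theorem}\label{T:stamps}
If $d\geq2$ and $k$ is sufficiently large in terms of $d$, then
\[
n(d,k)=e^{O(\sqrt d\log d)}\,\frac{k^d}{d!}.
\]
\end{theorem}

Let us say where the missing factor $e$ comes from. In an abelian group we take a random basis of a small quotient, where the logarithm is harmless, and replace each of its elements by a `line' in such a way that many $d$-tuples of lines add up to the whole kernel. Liftings of this kind are familiar for linear covering codes over a field~\cite{Dav}. To make them work in every abelian group, we choose the directions of the lines from the soliton distribution of Luby's LT codes~\cite{Luby}. In a group that is far from abelian we gain instead by multiplying the same sets in many different orders. A structural argument shows that one of these two methods always applies. The proof of Theorem~\ref{T:all} builds on the idea, used in~\cite{Jia,KL2}, of cutting a chain of subgroups into pieces.

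The paper is organised as follows. Sections~2 and~3 contain the probabilistic and the group theoretic tools. We prove Theorem~\ref{T:all} in Section~4, Theorems~\ref{T:abelian} and~\ref{T:stamps} in Section~5, and Theorem~\ref{T:main} in Section~6. Section~5 needs only Section~2 and Lemma~\ref{L:prog}, and does not depend on the classification. All groups are finite, apart from the lattices in Section~5, and logarithms are natural.

\section{Probabilistic Tools}

The first tool can be found in~\cite{AS}.

\begin{theorem}[Janson's Inequality]\label{Janson}
Let $R$ be a random subset of a finite set, whose elements are chosen independently, and let $\mathcal F$ be a family of subsets. Put $\mu=\sum_{F\in\mathcal F}\Pr(F\subseteq R)$, and let $\Delta$ be the sum of $\Pr(F\cup F'\subseteq R)$ over all ordered pairs of distinct intersecting members of $\mathcal F$. Then the probability that $R$ contains no member of $\mathcal F$ is at most $e^{-\mu+\Delta}$.
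\end{theorem}

The second is a case of the covering bound of Lov\'asz~\cite{Lov} and Stein~\cite{Stein}. To prove it, put each element in $Z$ with probability $\log|W|/|W|$ and add one element for each point left uncovered.

\begin{theorem}\label{covering}
If $W$ is a non-empty subset of a group $Q$, then $Q=ZW$ for some set $Z$ with $|Z|\leq(1+\log|W|)|Q|/|W|$.
\end{theorem}

We identify the non-empty subsets of $\{1,\ldots,j\}$ with their characteristic vectors in $\Z^j$. A family of $j$ such subsets is \emph{triangular} if it can be ordered so that each member has exactly one element lying in no earlier member. The matrix of such a family is unitriangular up to permutations of its rows and columns. So its inverse has integer entries of absolute value at most $2^j$.

Following~\cite{Luby}, put $\nu(v)=1/j$ if $|v|=1$, and
\[
\nu(v)=\frac{1}{(j-1)\binom{j-2}{|v|-2}}\qquad\text{if }|v|\geq2.
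\]
The sets of size $i\geq2$ have total mass $j/(i(i-1))$, so $\sum_v\nu(v)=j$. Let $\Psi_j$ be the sum of $\prod_{v\in\mathcal T}\nu(v)$ over all triangular families $\mathcal T$. Clearly $\Psi_j\leq j^j/j!\leq e^j$.

\begin{lemma}\label{soliton}
$\Psi_j\geq\exp\{j-O(\sqrt j\log j)\}$.
\end{lemma}

\begin{proof}
Let $r=\lfloor\sqrt j\rfloor$, $h=\lfloor j/r\rfloor-1$ and $a_0=j-hr$, so that $r\leq a_0<2r$. Divide the times $1,\ldots,hr$ into $h$ consecutive blocks of length $r$, and let $a_1,\ldots,a_{hr}$ be non-negative integers whose sum over each block is $r$.

We build a triangular family as follows. At time $0$ choose $a_0$ singletons and call their elements reached. At time $s\geq1$, let $u_s$ be the least reached element other than $u_1,\ldots,u_{s-1}$. It exists because $a_0+\cdots+a_{s-1}\geq s$. Choose $a_s$ elements which have not yet been reached. For each such element $u$ choose a set $v$ with
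\[
\{u_s,u\}\subseteq v\subseteq\{u_1,\ldots,u_s,u\},
\]
and call $u$ reached. The total mass of the choices for $v$ is
\[
\frac1{j-1}\sum_{i=0}^{s-1}\binom{s-1}{i}\Big/\binom{j-2}{i}=\frac1{j-s}.
\]
The final family determines all the choices, since the sets chosen at time $s$ are its members which contain $u_s$ and have exactly one element outside $\{u_1,\ldots,u_s\}$. Hence
\[
\Psi_j\geq\sum_{a_1,\ldots,a_{hr}}j!\prod_{s=0}^{hr}\frac{(j-s)^{-a_s}}{a_s!}
\geq\frac{j!}{a_0!\,j^{a_0}}\prod_{i=0}^{h-1}\frac{r^r}{r!\,(j-ir)^r}.
\]
The lemma follows because $\prod_{i=0}^{h-1}(j-ir)^r\leq j^rj!$ and $r^r/r!\geq e^{r-1}/\sqrt r$.
\end{proof}

\section{Group Theoretic Tools}

By the classification, all but finitely many non-abelian simple groups $S$ are alternating or of Lie type, and $|\Out(S)|=O(\log|S|)$. We use the following standard facts about the groups of Lie type; see~\cite[Chapter~2]{Carter} and~\cite[Chapter~5]{KlL}.

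Let $S$ be such a group, other than the Tits group, with field parameter $f$. Let $B$ be a Borel subgroup and $U$ its unipotent radical. Then $U$ is a Sylow subgroup in the defining characteristic and $B/U$ is abelian. Let $W$ be the Weyl group and $I$ its set of simple reflections. We call $r=|I|$ the rank of $S$, and we identify the elements of $W$ with fixed representatives in $S$. Let $w_0$ be the longest element, let $U^-=w_0^{-1}Uw_0$, and put $V_w=U^-\cap w^{-1}Uw$. For $J\subseteq I$, let $W_J=\langle J\rangle$ and $P_J=BW_JB$.

\begin{theorem}\label{Bruhat}$ $
\begin{itemize}
\item[(a)] If $J\subseteq J'\subseteq I$, then $P_{J'}$ is the disjoint union of the sets $wV_wP_J$, where $w$ runs over the shortest representatives of the left cosets of $W_J$ in $W_{J'}$. Each of these sets has size $|V_w||P_J|$.
\item[(b)] If $s\in I$ and $sw$ is longer than $w$, then $V_w$ is a subgroup of $V_{sw}$ of index at least $f$.
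\item[(c)] We have $|S|\leq|U|^3$ and $|U|=f^{\Theta(r^2)}$. If $r>8$ and $s\leq r$, then $U$ maps onto the group of $s\times s$ unitriangular matrices over a field of order $f$ or $f^2$.
\end{itemize}
\end{theorem}

The next result follows from the P\'alfy--Wolf bound for completely reducible solvable linear groups and Gasch\"utz's theorem; see~\cite[Theorems~1.12 and~3.5]{MW}.

\begin{theorem}\label{Fitting}
If $R$ is solvable with Fitting subgroup $F$, then $|R/F|\leq|F|^{9/4}$.
\end{theorem}

The following theorem of Elashiry and Passman~\cite{EP} sharpens a result of Blyth~\cite{Blyth}.

\begin{theorem}\label{rewritable}
Suppose that a group has no $k$ elements whose $k!$ ordered products are all distinct. Then it has a normal subgroup whose index, and the order of whose derived subgroup, are bounded in terms of $k$.
\end{theorem}

Call $\Alt(m)$ a \emph{giant} if $m\geq7$.

\begin{lemma}\label{perm}
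Let $P$ be a permutation group of degree $t$.
\begin{itemize}
\item[(a)] The product of the orders of the composition factors of $P$ which are not giants is at most $720^t$.
\item[(b)] The degrees $m$ of the giant composition factors have sum at most $3t$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a) we prove the bound $720^{t-s}$, where $s$ is the number of orbits, by induction on $t$. If $P$ is intransitive, apply induction to its actions on one orbit and on the remaining points. The kernel of the first action embeds as a normal subgroup in the image of the second. If $P$ is transitive and has a system of $h$ non-trivial blocks, then the action on the blocks contributes at most $720^{h-1}$ and its kernel, by the intransitive case, at most $720^{t-h}$. If $P$ is primitive, then it contains $\Alt(t)$ or has order less than $4^t$, by Praeger and Saxl~\cite{PS}.

For (b), note that the exponent of $2$ is at least $m/3$ in $|\Alt(m)|$ for $m\geq7$, and less than $t$ in $t!$.
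\end{proof}

\begin{lemma}\label{reorder}
Let $1=N_0\leq\cdots\leq N_r=N$ be normal subgroups of $K$. For each $i$ choose a transversal of $N_{i-1}$ in $N_i$. If $K$ centralises $N_i/N_{i-1}$, we may instead choose several subsets of $N_i$ whose product maps onto $N_i/N_{i-1}$. Conjugate each chosen set by any element of $K$ and multiply the results in any order. Then the product is $N$.
\end{lemma}

\begin{proof}
By induction in $K/N_1$, the sets chosen for $i\geq2$ give an element of every coset of $N_1$ in $N$. Fix such a choice of elements. The sets chosen for $i=1$ can then be moved to the right-hand end at the cost of conjugating them, and their product is still $N_1$.
\end{proof}

\section{Proof of Theorem~\ref{T:all}}

A \emph{progression} of length $l$ is a set given in the form $\{1,g,\ldots,g^{l-1}\}$. We first show how to cut a product of progressions.

\begin{lemma}\label{L:prog}
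Let $P_1,\ldots,P_r$ be progressions of lengths $l_1,\ldots,l_r\geq2$, and put $\tau_a=l_{a+1}\cdots l_r$. Let $x_1,\ldots,x_j\geq1$ have product $\tau_0$, and put $\theta_i=x_{i+1}\cdots x_j$. We can replace some of the $P_a$ by products of progressions in $\langle P_a\rangle$ containing them, and then bracket the whole product as $Y_1\cdots Y_j$, so that the following hold.
\begin{itemize}
\item[(a)] Each $Y_i$ is a product of some of the $P_a$ and at most two new progressions. The product of their lengths is at most $8x_i$, and $Y_i=\{1\}$ if $x_i=1$.
\item[(b)] If $\theta_i<\tau_a\leq\theta_{i-1}$, then $P_{a+1}\cdots P_r\subseteq Y'Y_{i+1}\cdots Y_j$ for a set $Y'$ of size at most $8\tau_a/\theta_i$.
\end{itemize}
\end{lemma}

\begin{proof}
If some $\theta_i$ lies strictly between $\tau_a$ and $\tau_{a-1}$, we split $P_a=\{1,g,\ldots,g^{l_a-1}\}$. That is, we replace it by the product of the sets $\{1,g^{2^c}\}$ with $1\leq 2^c<l_a$, in decreasing order of $c$. Give the factor $\{1,g^{2^c}\}$ the position $2^c\tau_a$, and give an unsplit $P_a$ the position $\tau_a$. Let $Y_i$ be the product of the factors with positions in $[\theta_i,\theta_{i-1})$.

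At most two split progressions contribute to $Y_i$, and each contributes a progression. The length of a factor is the ratio of the next larger position (or $\tau_0$) to its own. The only exception is the first factor of a split progression, whose length is at most twice this ratio. Moreover, the position following the largest one in $Y_i$ is at most $2\theta_{i-1}$. This gives (a). For (b), apply the same estimate to the factors with positions in $[\theta_i,\tau_a)$.
\end{proof}

A \emph{step} is a pair $(K,H)$ of subgroups of $G$ with $H\leq K$. Its \emph{index} is $|K:H|$, and a \emph{cover} of it is a set $T$ with $TH=K$. Along a descending chain of subgroups, the product of covers of the successive steps is a cover of the whole.

Fix a large absolute constant $C_0$. We call $(K,H)$ \emph{elementary} if there are a normal subgroup $N$ of $K$ contained in $H$, and at most $C_0$ chains $N\leq V_1<\cdots<V_s\leq K$, such that:
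\begin{itemize}
\item in each chain, $V_s/N$ is nilpotent of order at most $|K:H|$;
\item one element $w\in K$ can be attached to each member $V$ of each chain so that the sets $wVH$ cover $K$.
\end{itemize}
A step is \emph{divisible} if it can be refined into a chain of elementary steps.

\begin{lemma}\label{L:divisible}$ $
\begin{itemize}
\item[(a)] If $K/N$ is simple of Lie type with Borel subgroup $B/N$, then $(K,B)$ is divisible.
\item[(b)] If $H$ is subnormal in $K$, then $(K,H)$ is divisible.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), descend through parabolic subgroups by deleting one simple reflection at a time, and use Theorem~\ref{Bruhat}(a). If at most eight reflections remain, then there are boundedly many coset representatives $w$, and each $V_w$ can form its own chain. Otherwise the Weyl group has type $A$, $B$ or $D$, and we delete the end node which leaves a diagram of the same type. In types $A$ and $B$ the shortest coset representatives form one sequence $1,s_1,s_2s_1,\ldots$, in which each term is obtained from the previous one by multiplying on the left by a simple reflection and is longer than it. In type $D$ they are covered by two such sequences. By Theorem~\ref{Bruhat}(b), the groups $V_w$ form at most two chains.

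For (b) we may assume that $K/H$ is simple. Normal steps of prime index and steps of bounded index are elementary. Groups of Lie type are dealt with by (a), since Borel subgroups are solvable. Finally, the step from $\Alt(m)$ to a point stabiliser is elementary. Indeed, take an even cycle of length $m$ or $m-1$ which moves the point. Its powers represent all the cosets with at most one exception.
\end{proof}

\begin{lemma}\label{L:cut}
There is an absolute constant $C\geq60$ with the following property. Take any sequence of divisible steps, not necessarily forming a chain. Let $x_1,\ldots,x_j\geq1$ have product at least the product of their indices. Then there are covers $T_1,T_2,\ldots$ of the steps and sets $X_i$ with $|X_i|\leq Cx_i$ such that $T_1T_2\cdots=X_1\cdots X_j$.
\end{lemma}

\begin{proof}
First consider one elementary step and one of its chains. As $V_s/N$ is nilpotent, the chain refines to a composition series of $V_s/N$. So $(V_s,N)$ has a cover $P_1\cdots P_r$ by progressions of prime lengths such that, for each member $V$, the step $(V,N)$ is covered by a tail $P_{a+1}\cdots P_r$ with $\tau_a=|V/N|$. Decrease the $x_i$ until their product is $\tau_0$ and apply Lemma~\ref{L:prog}.

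For each member $V$ with $\theta_i<|V/N|\leq\theta_{i-1}$, add to $Y_i$ the set $wY'$, with $Y'$ as in part (b) of that lemma. If $V=N$, add $w$ to $Y_j$. The orders at least double along the chain, so the enlarged set $Y_i$ has size at most $8x_i+16x_i+1\leq25x_i$. All the $Y_i$ contain $1$. Taking unions over the chains, we therefore get a cover $X_1\cdots X_j$ of the step with $|X_i|\leq25C_0x_i$.

In general, we may assume that all the steps are elementary and that the two products are equal. Partition a segment in two ways: into consecutive intervals whose lengths are the logarithms of the indices, and into consecutive intervals of lengths $\log x_i$. If the interval of a step lies inside one interval of the second partition, cover the step by a transversal. Cover each remaining step as above, cutting it according to its overlaps with the second partition. Let $X_i$ be the product of the sets belonging to the $i$th interval of the second partition. At most two steps which have been cut contribute to it, so $|X_i|\leq(25C_0)^2x_i$.
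\end{proof}

Theorem~\ref{T:all} follows by applying Lemma~\ref{L:cut} to the step $(G,1)$.

\section{Proofs of Theorems~\ref{T:abelian} and~\ref{T:stamps}}

In this section groups are written additively, $jA$ is the $j$-fold sumset of $A$, and $j$ is larger than a suitable absolute constant. A \emph{system of lines} in an abelian group $H$ consists of a subset $S_v$ for each non-empty $v\subseteq\{1,\ldots,j\}$, such that $\sum_{v\in\mathcal T}S_v=H$ for every triangular family $\mathcal T$. For example, the sets $\Z_pv$ form a system of lines in $\Z_p^j$. Large cyclic groups have almost equally small systems.

\begin{lemma}\label{L:cyclic}
If $m\geq2^{3j^2}$, then $\Z_m$ has a system of lines of size at most $(1+j^{-2})m^{1/j}$.
\end{lemma}

\begin{proof}
Let $q=\lfloor m^{1/j}\rfloor\geq2^{3j}$. We first find a surjective homomorphism $\phi:\Z^j\to\Z_m$ whose kernel contains vectors close to $qe_1,\ldots,qe_j$. As $m-q^j\leq2jq^{j-1}$, we can write
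\[
m=q^j+cq^{j-1}-aq^{j-2}+\sum_{i=0}^{j-3}c_iq^i,
\]
with $c=O(j)$, $q<a\leq2q$ and $0\leq c_i<q$. Put $s=\lfloor\sqrt a\rfloor$, $u_{j-2}=c-s$, $u_i=\lfloor c_i/s\rfloor$ for $0\leq i\leq j-3$, and $u_{-1}=0$. Let $g=q^{j-1}+\sum_{i=0}^{j-2}u_iq^i$. Then
\[
m=(q+s)g+\sum_{i=0}^{j-2}r_iq^i,
\]
where $r_{j-2}=s^2-a-sc-u_{j-3}$ and $r_i=c_i-su_i-u_{i-1}$ for $i\leq j-3$. All of $s$, $u_i$ and $r_i$ are $O(j\sqrt q)$. Define $\phi(e_i)=q^{i-1}$ for $i<j$, and $\phi(e_j)=g$. The kernel contains $qe_i-e_{i+1}$ for $i\leq j-2$, and also
\[
qe_{j-1}-e_j+\sum_{i=0}^{j-2}u_ie_{i+1}\qquad\text{and}\qquad(q+s)e_j+\sum_{i=0}^{j-2}r_ie_{i+1}.
\]
These are the columns of a matrix $\Lambda$ whose entries differ from those of $qI$ by $O(j\sqrt q)$.

Let $V$ be the matrix whose columns are the members of a triangular family. The map $t\mapsto\phi(Vt)$ is onto. Its kernel contains the columns of $V^{-1}\Lambda V$, whose entries differ from those of $qI$ by $O(j^32^j\sqrt q)$. Reducing into the centred parallelepiped spanned by these columns, we see that every value is attained with
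\[
|t_i|\leq q/2+O(j^42^j\sqrt q)\leq q/2+q/(3j^2)\qquad\text{for all }i.
\]
So we can take $S_v=\{t\phi(v):t\in\Z,\ |t|\leq q/2+q/(3j^2)\}$.
\end{proof}

We now combine the lines with a random basis of a small quotient. From here on, $\eta_j$ stands for a quantity which is $O(\log j/\sqrt j)$, not necessarily the same at each occurrence.

\begin{lemma}\label{L:lift}
Let $Z_0$ and $Y$ be abelian groups with $|Z_0|\leq2^{j^2}$. Then
\[
b_j(Z_0\times Y)\leq(1+\eta_j)\frac je\left(2^{j^2}|Y|\right)^{1/j}.
\]
\end{lemma}

\begin{proof}
By adding a direct factor to $Z_0$ we may assume that $|Z_0|\geq2^{j^2-1}$. Let $Y_1$ be maximal among the subgroups of $Y$ which have a series with factors of the form $\Z_p^j$, $p$ prime. Then $Y/Y_1$ has no subgroup $\Z_p^j$, so it is a direct sum of fewer than $j$ cyclic groups. Let $Z_1$ be the sum of those of order less than $2^{3j^2}$. Then $Z=Z_0\times Z_1$ is a quotient of $Z_0\times Y$, and $\log|Z|=O(j^3)$.

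The kernel $H$ of the quotient map has a series whose factors are groups $\Z_p^j$ and fewer than $j$ cyclic groups to which Lemma~\ref{L:cyclic} applies. Lifting the lines from these factors and adding them, we obtain a system of lines in $H$ with
\[
|S_v|\leq(1+j^{-2})^j|H|^{1/j}.
\]

Put $\mu=4\log|Z|$ and $L=(\mu|Z|/\Psi_j)^{1/j}$, so that $L\geq2^j/e$. Let $R$ contain each pair $(v,z)$, where $z\in Z$, independently with probability $L\nu(v)/|Z|$. This number is less than $1$, and $\mathbb E|R|=jL$. Fix $z_0\in Z$, and let $\mathcal F$ consist of the sets of $j$ pairs whose first coordinates form a triangular family and whose second coordinates have sum $z_0$. The expected number of members of $\mathcal F$ inside $R$ is $L^j\Psi_j/|Z|=\mu$.

Fix $i$ pairs, where $1\leq i<j$. Summing over the ways of completing them to a member of $\mathcal F$, the probabilities that the $j-i$ new pairs lie in $R$ add up to at most
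\[
\frac{(jL)^{j-i}}{(j-i)!\,|Z|}\leq\frac{e^jL^{j-i}}{|Z|}=\frac{\mu e^j}{\Psi_j}L^{-i}.
\]
Hence, by Lemma~\ref{soliton},
\[
\frac{\Delta}{\mu}\leq\frac{\mu e^j}{\Psi_j}\left(\left(1+\frac1L\right)^j-1\right)\leq\frac{e^{O(\sqrt j\log j)}}{2^j}\leq\frac12.
\]
By Janson's inequality, $R$ contains no member of $\mathcal F$ with probability at most $|Z|^{-2}$. The union bound and Chebyshev's inequality now give a set $R$ of size at most $(j+1)L$ which contains a member of $\mathcal F$ for every $z_0$.

Lift each $z\in Z$ to $\tilde z\in Z_0\times Y$, and let $A$ be the union of the sets $\tilde z+S_v$ over $(v,z)\in R$. Then $jA$ contains every coset of $H$. Also $|A|\leq(1+O(1/j))\,j\,(\mu|Z||H|/\Psi_j)^{1/j}$, and Lemma~\ref{soliton} gives the stated bound.
\end{proof}

We prove Theorem~\ref{T:abelian} in a more flexible form, which will be needed in Section~6.

\begin{theorem}\label{T:flexible}
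Let $E$ be an abelian group of order $xyx'$, where $x,x'\geq1$ are real and $y$ is sufficiently large in terms of $j$. Then $E=X+jA+X'$, where
\[
|X|\leq8x,\qquad|X'|\leq8x',\qquad|A|\leq(1+\eta_j)\frac je\,y^{1/j}.
\]
Moreover $X=\{0\}$ if $x=1$, and $X'=\{0\}$ if $x'=1$.
\end{theorem}

\begin{proof}
Put $u=y^{1/j}/j^4$ and $z=2^{(j-1)^2}/8$. Write $E$ as a direct sum of cyclic groups, regard these as progressions, and apply Lemma~\ref{L:prog} with the five numbers $x$, $x'$, $u$, $z$ and $y/(uz)$. We get $E=X+X'+U+Q_1+Q_2$, where each $Q_i$ is the sum of a subgroup and at most two progressions.

Replace each of these progressions $\{0,g,\ldots,(l-1)g\}$ by a direct factor $\Z_l$. This turns $Q_1$ and $Q_2$ into abelian groups $Z_0$ and $Y$ of orders at most $8z$ and $8y/(uz)$. Sending the residue $t\in\{0,\ldots,l-1\}$ to $tg$ defines a map $\phi$ from $Z_0\times Y$ onto $Q_1+Q_2$. When we add $j-1$ elements, each of the at most four new coordinates has fewer than $j$ possible carries. So there is a set $F$ of size at most $j^4$ such that
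\[
\phi(a_1+\cdots+a_{j-1})\in\phi(a_1)+\cdots+\phi(a_{j-1})+F
\]
for all $a_1,\ldots,a_{j-1}$. By Lemma~\ref{L:lift}, $Z_0\times Y$ has a basis $A'$ of order $j-1$ with
\[
|A'|\leq(1+\eta_j)\frac je\,(64y/u)^{1/(j-1)}=(1+\eta_j)\frac je\,y^{1/j}.
\]
Since $|U+F|\leq8y^{1/j}$, we can take $A=\phi(A')\cup(U+F)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:abelian}]
The lower bound is~\eqref{EQ:lower}. For large $d$, the upper bound is Theorem~\ref{T:flexible} with $j=d$ and $x=x'=1$. For bounded $d$ it follows from Lemma~\ref{L:prog}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:stamps}]
Clearly $n(d,k)\leq\binom{k+d}{d}$. For the lower bound, let $N$ be large and $M=\lceil N^{1-1/d}\rceil$. Take a smallest basis of order $d-1$ of $\Z_M$, represented by integers in $[0,M)$, together with all the multiples of $M$ in $[0,N]$. Every integer in $[dM,N]$ is a sum of $d$ of these numbers. The integers below $dM$ can be written with $d$ digits in base $\lceil(dM)^{1/d}\rceil$, which requires only $o(N^{1/d})$ further numbers as $N\to\infty$. By Theorem~\ref{T:abelian} we have used at most $(1+\eta_d)(d!\,N)^{1/d}$ numbers in all, and the result follows.
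\end{proof}

\section{Proof of Theorem~\ref{T:main}}

Let $d$ be large in terms of $\eps$, and suppose that there is a sequence of groups $G$ of orders $n\to\infty$ with
\begin{equation}\label{EQ:bad}
b_d(G)>(1+\eps)\frac de\,n^{1/d}.
\end{equation}
Since $(d!)^{1/d}\geq d/e$, it is enough to derive a contradiction. We keep $d$ fixed, we take $n$ large, and we pass to subsequences when convenient. The constants in the $O$-notation are absolute. On the other hand, \emph{bounded} means bounded along the sequence, and such a bound may depend on $d$.

The \emph{weight} of a section $K$ of $G$ is the limit of $\log|K|/\log n$. We call $K$ \emph{almost abelian} if it has a subgroup of bounded index whose derived subgroup has bounded order. By passing to a subsequence we may assume that, if $K$ is not almost abelian, then it is not almost abelian along any subsequence. A section $K_1/K_2$ is \emph{reachable} if there is a subgroup $G_1\geq K_1$ such that $|G:G_1|\leq n^{1/d^2}$ and the step $(G_1,K_1)$ is divisible. Subnormal subgroups and quotients of reachable sections are reachable. Put
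\[
\delta=(\log d)^{-1/2},\qquad k=\lfloor\delta d\rfloor,\qquad q=(n/k!)^{1/d},
\]
and note that $q^k\leq n^\delta$.

Our first claim says that, under~\eqref{EQ:bad}, there cannot be $k$ sets of size about $q$ whose $k!$ orderings can all be put to use.

\claim{1}{No reachable section $K$ has normal subgroups $N\leq D$ with $|D|\leq q^{k+1/2}$, and a subgroup $F$ with $K=NF$, such that both of the following hold.}
\begin{itemize}
\item[(a)] \emph{There are $a_1,\ldots,a_k\in F$ whose $k!$ ordered products are distinct modulo $N$ and equal modulo $D$.}
\item[(b)] \emph{There are subsets $X_1,\ldots,X_k,Y$ of $N$, with $|X_i|\leq Cq$ and $|Y|\leq C^k|N|/q^k$, such that $YX_{\pi(1)}^{g_1}\cdots X_{\pi(k)}^{g_k}=N$ for all permutations $\pi$ and all $g_1,\ldots,g_k\in F$.}
\end{itemize}

\smallskip

Suppose otherwise. Let $A=\bigcup_iX_ia_i$ and $a_\pi=a_{\pi(1)}\cdots a_{\pi(k)}$. By (b), the set $YzA^k$ contains $Nza_\pi$ for all $z\in F$ and all $\pi$. Apply Theorem~\ref{covering} in $D/N$ to a translate of the set of the $a_\pi$. We get a set $Z\subseteq F$ with $D\subseteq YZA^k$ and
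\[
|YZ|\leq y:=\frac{C^k(1+\log k!)|D|}{k!\,q^k}\leq q.
\]
Write $K=K_1/K_2$ and $D=D_1/K_2$, and lift all these sets to $K_1$. Let $J$ be a transversal of the subgroup $G_1$ in the definition of reachability. Then $G=JT_1T_2YZA^k$ for all covers $T_1$ of $(G_1,D_1)$ and $T_2$ of $(K_2,1)$. These two steps are divisible, and the product $m$ of their indices satisfies
\[
|J|\,m\,y=C^k(1+\log k!)\,q^{d-k}\leq(2Cq)^{d-k}.
\]
Apply Lemma~\ref{L:cut} with the $d-k$ numbers $2Cq/|J|,\,2Cq,\ldots,2Cq,\,2Cq/y$. Multiply the first resulting set by $J$ and the last by $YZ$. This expresses $G$ as a product of $d-k$ sets of size at most $2C^2q$ and $k$ copies of $A$. So
\[
b_d(G)\leq2C^2dq=2C^2(k!)^{-1/d}\,d\,n^{1/d}.
\]
As $(k!)^{1/d}\to\infty$ with $d$, this contradicts~\eqref{EQ:bad}.

The next three claims are applications of Claim~1.

\claim{2}{Let $K$ be a reachable nilpotent section whose order has no prime factor greater than $n^{1/d^2}$. If a normal subgroup $M$ of $K$ has weight greater than $\delta$, then $K/M$ is almost abelian.}

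Choose normal subgroups $K=M_0\geq\cdots\geq M_r=M$, with $r$ bounded and with successive indices at most $n^{2/d^2}$. If the claim fails, let $i$ be least such that $K/M_i$ is not almost abelian. Then $K/M_{i-1}$ has a subgroup $K^*/M_{i-1}$ of bounded index whose derived subgroup $D/M_{i-1}$ has bounded order. Put $N=M_i$. The group $K^*/N$ is not almost abelian, so Theorem~\ref{rewritable} gives elements of $K^*$ satisfying (a).

Choose a normal subgroup $N_0\leq N$ of $K$ with $q^k\leq|N/N_0|\leq q^kn^{1/d^2}$, and work in the reachable section $K^*/N_0$. We have $|D/N_0|\leq q^{k+1/2}$. The group $N/N_0$ has a series whose factors are of prime order and are centralised by $K^*$. Cover these factors by progressions, and apply Lemma~\ref{L:prog} with the numbers $|N/N_0|/q^k,q,\ldots,q$ to obtain $Y,X_1,\ldots,X_k$. By Lemma~\ref{reorder}, (b) holds with $F=K^*/N_0$. This contradicts Claim~1.

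\claim{3}{A reachable section which is a direct product of non-abelian simple groups, each of order at most $n^{1/d^4}$, has weight at most $2\delta$.}

Otherwise it has a quotient $K=F\times N_1\times\cdots\times N_k$, where $F$ is a product of $\binom k2$ of the simple factors and $q\leq|N_i|\leq qn^{1/d^4}$. Put $D=K$ and $N=N_1\times\cdots\times N_k$. Index the factors of $F$ by the pairs $\{i,i'\}$. In the factor with this index, let $a_i$ and $a_{i'}$ have coordinates which do not commute, and let the other elements have trivial coordinates. An ordered product then determines the order, so (a) holds. By Theorem~\ref{T:all} we have $N_i=Y_iX_i$ with $|X_i|\leq Cq$ and $|Y_i|\leq C|N_i|/q$. Since $F$ centralises $N$, (b) holds with $Y=Y_1\cdots Y_k$. Again this contradicts Claim~1.

\claim{4}{A quotient $P$ of $G$ which is a permutation group of degree $t\leq d^{-3}\log n$ has weight at most $2\delta$.}

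Suppose not, so that $t\to\infty$. We construct a subgroup $K$ of $P$, together with an ascending series of normal subgroups of $K$. Start with $K=P$ and the trivial series.

If $N$ is the current top of the series, a \emph{move} is the following operation. As long as $K/N$ has a minimal normal subgroup which is not a power of a giant, append it to the series as a \emph{spare} factor and update $N$. Then take a minimal normal subgroup $M/N\cong\Alt(m)^r$, where $m\geq7$. The group $K$ acts on $rm$ points through $\Aut(M/N)=\Sym(m)\wr\Sym(r)$, and $rm\leq3t$ by Lemma~\ref{perm}(b). Choose a set $\Omega$ of these points and replace $K$ by the stabiliser of $\Omega$. Append to the series the group of those elements of $M/N$ which move only points of $\Omega$. We use three kinds of move.
\begin{itemize}
\item In a \emph{full} move $\Omega$ contains all the points, and $K$ does not change.
\item In a \emph{partial} move $\Omega$ is arbitrary, and $|K|$ drops by a factor of at most $2^{3t}$. Note that adding one point to $\Omega$ multiplies the order of the appended factor by at most $3t$.
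\item In a \emph{small} move $\Omega$ consists of five points belonging to one simple factor. The appended factor is $\Alt(5)$, and $|K|$ drops by a factor of at most $(3t)^5$.
\end{itemize}

We play $k$ rounds, and in each we keep track of the product of the orders of the non-spare factors appended in that round. Make full moves as long as this product stays at most $q$. Then make one partial move to bring it into $(q/3t,q]$, and $O(\log t)$ small moves to bring it into $(q/60,q]$. Let $N$ be the top of the series after the last round. Make $\lceil\log t\rceil$ further small moves, and let $D$ be the new top.

At all times $|P:K|\leq2^{3tk}(3t)^{O(k\log t)}\leq n^{1/d^2}$. By Lemma~\ref{perm}(a), the top of the series always has order at most $720^tq^k\leq q^{k+1/2}$. As $|P|>n^{2\delta}$, the top never reaches $K$, so all these moves can be made. The final group $K$ is reachable.

The group $D/N$ has unboundedly many non-abelian composition factors, so it is not almost abelian, and Theorem~\ref{rewritable} gives elements of $D$ satisfying (a). Let $X_i$ be a product of transversals for the non-spare factors of round $i$, and let $Y$ be a product of transversals for the spare factors inside $N$. Then $|X_i|\leq q$ and $|Y|\leq60^k|N|/q^k$. By Lemma~\ref{reorder}, (b) holds with $F=K$, contradicting Claim~1.

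\medskip

We can now describe the structure of $G$. Let $R$ be its solvable radical.

\claim{5}{There is a subnormal subgroup $K\geq R$ of weight $1-O(\delta\log\log d)$ such that $K/R$ is a direct product, possibly empty, of simple groups of Lie type of bounded rank, each of order greater than $n^{1/d^4}$.}

Let $M$ be a normal subgroup of a quotient of $G$, and suppose that $M$ is a direct product of non-abelian simple groups. Call a factor \emph{big} if its order exceeds $n^{1/d^4}$. There are at most $d^4$ big factors, and the other factors have total weight at most $2\delta$ by Claim~3. We may assume that each big factor is alternating, or of Lie type with rank tending to infinity, or of Lie type with bounded rank.

Each big alternating factor has degree $o(\log n)$. Conjugation gives an action of $G$ on the union of their natural domains, and the image contains their product. By Claim~4 they have total weight at most $2\delta$.

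If there are big factors whose rank tends to infinity, let $U$ be the product of the unipotent radicals of their Borel subgroups. It is nilpotent, it is reachable by Lemma~\ref{L:divisible}, and the primes dividing its order are $n^{o(1)}$. Apply Theorem~\ref{Bruhat}(c) to one of these factors with $s=\lfloor\sqrt r\rfloor$. This gives a quotient of $U$ of weight $0$ and of unbounded derived length, which is therefore not almost abelian. By Claim~2, $U$ has weight at most $\delta$. So these factors have total weight at most $3\delta$.

Thus all but $7\delta$ of the weight of $M$ lies in big factors of bounded rank. Apply this to the socle $M$ of $G/R$, and let $K/R$ be the product of those factors. It remains to bound the weight of $(G/R)/M$. The number $t$ of simple factors of $M$ is $O(\delta\log n)$, and the product of their outer automorphism groups has weight $O(\delta)$. As $M$ has trivial centraliser, it is enough to bound the weight of the permutation group that $G$ induces on these $t$ factors.

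Let $P$ be any quotient of $G$ which is a permutation group of degree $t$, and let $m_0\geq7$. Let $Q$ be the largest normal subgroup of $P$ with no composition factor $\Alt(m)$, $m>m_0$. By Lemma~\ref{perm}, $\log|Q|=O(t\log m_0)$. The socle of $P/Q$ has trivial centraliser and is a product of at most $3t/m_0$ giants. By the above it has weight $O(\delta)$, and hence so does the kernel of the action of $P/Q$ on its factors. So $P$ has a quotient of degree at most $3t/m_0$, and the logarithm of the order of the kernel is $O(t\log m_0+\delta\log n)$.

Use this reduction first with $m_0=\log d$ and then with $m_0=d^3$. The weights lost are $O(\delta\log\log d)$ and $O(\delta)$ respectively. The remaining quotient has degree at most $d^{-3}\log n$, so it has weight at most $2\delta$ by Claim~4. This proves the claim.

\claim{6}{Every reachable nilpotent section has a subnormal series in which $O(\log d)$ abelian factors carry all but at most $3\delta$ of the weight.}

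For a prime $p>n^{1/d^2}$, the Sylow $p$-subgroup has order at most $p^{d^2}$, and so has derived length $O(\log d)$. The same is true of the derived length of the product of these Sylow subgroups. Let $E$ be the product of the other Sylow subgroups. If its weight exceeds $3\delta$, choose a normal subgroup $M$ whose weight is within $1/d^2$ of half that of $E$. By Claim~2 the group $E/M$ is almost abelian, so it has an abelian section of the same weight. Now repeat the argument with $M$. The process stops after $O(\log(1/\delta))$ rounds, and the claim follows.

\medskip

We are ready to finish the proof. From now on we put $q=n^{1/d}$ instead, and $\xi$ stands for quantities which tend to $0$ as $d\to\infty$. Take $K$ from Claim~5 and write $|K|=xq^h$, where $1\leq x\leq q$ and $h<d$ is an integer. Then $d-h\leq\xi d$. We will find sets $X$ and $S$ such that
\begin{equation}\label{EQ:K}
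K\subseteq XS^h,\qquad|X|=O(x),\qquad|S|\leq(1+\xi)\frac de\,q.
\end{equation}
This is enough. Indeed, Lemma~\ref{L:cut} gives a cover $X_1\cdots X_{d-h}$ of $(G,K)$ in which the last set has size at most $Cq/x$ and the others at most $Cq$. Multiply the last set by $X$ and add all these sets to $S$. We obtain a basis of order $d$ and of size at most $(1+\xi)dq/e$, contradicting~\eqref{EQ:bad}.

Apply Theorem~\ref{Bruhat} to each factor of $K/R$, take products, and pass to preimages in $K$. We get subgroups $R\leq U\leq B$, with $U/R$ nilpotent and $B/U$ abelian, and a decomposition
\[
K=\bigcup_w wV_wB
\]
into boundedly many sets. Here $V_{w_0}/R$ is conjugate to $U/R$, and $|V_{w_0}/R|\,|B|$ is at most $|K|$ and within a bounded factor of it. The factors of $K/R$ are big and have bounded rank. So there is a $c\in(0,1)$, independent of $n$, such that all their field parameters are at least $n^c$. Hence
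\begin{equation}\label{EQ:small}
|V_w/R|\,|B|\leq n^{-c}|K|\qquad\text{for }w\neq w_0.
\end{equation}
Note that $wV_wB=wTT'$ for all covers $T$ of $(V_w,R)$ and $T'$ of $(B,1)$.

Consider first $w=w_0$. By Theorem~\ref{Fitting}, the first $O(\log(1/\delta))$ factors of the upper Fitting series of $R$ carry all but $\delta$ of its weight. Apply Claim~6 to these factors, to $U/R$ and to $V_{w_0}/R$, all of which are reachable. This refines the two steps $(V_{w_0},R)$ and $(B,1)$ into a sequence of normal steps. Among them are $O(\log^2d)$ steps with abelian quotients, of total weight at least $1-\xi$.

Lay out consecutive intervals, starting from $0$, whose lengths are the logarithms of the indices of the steps. Make cuts at the points $\log x+i\log q$ for $0\leq i\leq h$, and call the $h$ intervals between consecutive cuts \emph{slots}. Call one of the chosen abelian steps \emph{long} if its interval contains at least $\sqrt d$ whole slots. The number of slots not contained in long steps is at most
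\[
\xi d+O(\sqrt d\log^2d)\leq\xi d.
\]

To a long step containing $j$ slots we apply Theorem~\ref{T:flexible}, with $y=q^j$ and with the other two parameters given by the leftover parts at its two ends. After lifting, its $j$ slots are all filled by one set of size at most $(1+\xi)jq/e$. To the stretches before, between and after the long steps we apply Lemma~\ref{L:cut}, with the same cuts. Each remaining slot is then filled by a product of at most three sets, of size $O(q)$ in all, and the interval before the first cut by a set of size $O(x)$. Let $X$ be the last-mentioned set multiplied on the left by $w_0$, and let $S$ be the union of the sets which fill the slots. Then $w_0V_{w_0}B\subseteq XS^h$, and the bounds in~\eqref{EQ:K} hold.

Finally let $w\neq w_0$. We apply Lemma~\ref{L:cut} to the steps $(V_w,R)$ and $(B,1)$, using~\eqref{EQ:small}. If $x\leq n^{c/2}$, we use $h$ numbers equal to $qn^{-c/(2d)}$. Otherwise we use the same $h$ numbers preceded by $xn^{-c/2}$. In both cases we multiply the first resulting set by $w$. It follows that $wV_wB$ is covered once we add the identity and $o(x)$ further elements to $X$, and $o(q)$ elements to $S$, as $n\to\infty$. There are only boundedly many $w$, so~\eqref{EQ:K} holds. This proves Theorem~\ref{T:main}.

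\end{document}
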